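\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Su}{\mathbb S^1}
\newcommand{\HH}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\inte}{\operatorname{int}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{On disks of least size spanning singular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\gamma:\Su\to\R^n$ be a closed curve made of finitely many regular $C^{1,\alpha}$ arcs, and let $D$ be the closed unit disk. We prove that
\[
\mathcal S(\gamma):=\inf\left\{\HH^2(f(D))\ \middle|\ f\in C^0(D;\R^n),\ f=\gamma\text{ on }\Su\right\}
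\]
is attained. This solves the Plateau problem for continuous disks when area is counted without multiplicity, as it is for a soap film. The curve need not be injective and may meet itself infinitely often, so that its image need not be a finite graph or a neighbourhood retract.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the Plateau problem for disks when the quantity to be minimized is the \emph{size}, that is, the Hausdorff measure of the image. Let $D\subset\R^2$ be the closed unit disk, let $\Su=\partial D$, and let $n\ge3$. We work with closed curves $\gamma:\Su\to\R^n$ satisfying the following hypothesis.
\begin{itemize}
\item[(H)] $\gamma$ is a concatenation of finitely many compact arcs of class $C^{1,\alpha}$, $0<\alpha\le1$, with nonvanishing derivative.
\end{itemize}
We write $\Gamma:=\gamma(\Su)$. The arcs may cross, overlap, form cusps, or touch along a Cantor set. The question is whether
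\begin{equation}\label{eq:problem}
\mathcal S(\gamma):=\inf\left\{\HH^2(f(D))\ \middle|\ f\in C^0(D;\R^n),\ f=\gamma\text{ on }\Su\right\}
\end{equation}
is a minimum.

When area is counted with multiplicity, existence goes back to Douglas and Rad\'o for Jordan curves, and it was studied for self-intersecting curves in \cite{Hass,Creutz}. In \eqref{eq:problem} different parts of the disk can save area by lying on top of each other. This produces the triple junctions of real films \cite{Almgren,Taylor}, but it removes all control on the parametrization. Problem \eqref{eq:problem} is the counterpart for disks of size minimization among currents \cite{Morgan}, and it is a continuous form of David's sliding Plateau problem \cite{DavidSurvey,DavidNotes}.

The direct methods of \cite{DGM,DDG,Labourie} extract from a minimizing sequence a minimal set $E$ with the right measure. What they leave open is whether $E$ is still a competitor. The usual strategy, described in \cite{DavidNotes}, is to retract a neighbourhood of $E$ onto $E$, and this calls for regularity up to the boundary. It was carried out by Fang \cite{Fang} when the boundary is a smooth surface in $\R^3$. The closest result to ours is due to David and Labourie \cite{DL}. They treat disjoint smooth Jordan curves under a geometric hypothesis which prevents three sheets from meeting along $\Gamma$, and which holds for curves on the boundary of a convex body in $\R^3$. For the local theory along a smooth curve see \cite{DavidCurve,DG}. Under (H) a retraction need not exist at all: a planar curve can enclose a region with infinitely many holes.

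\begin{theorem}\label{thm:intro}
Let $\gamma$ satisfy {\rm(H)}. Then there is a continuous map $f:D\to\R^n$ with $f=\gamma$ on $\Su$ and $\HH^2(f(D))=\mathcal S(\gamma)$. Moreover $f(D)\setminus\Gamma$ is a reduced minimal set in $\R^n\setminus\Gamma$ in the sense of Almgren.
\end{theorem}

For $n=3$ the film therefore obeys Plateau's laws away from $\Gamma$, by \cite{Taylor}. We do not claim that $f$ can be taken Lipschitz.

Let us describe the proof. We say that a compact set \emph{spans} $\gamma$ if $\gamma$ contracts in each of its neighbourhoods. Among spanning sets there is one of least measure, $E$, and this gives a lower bound for $\mathcal S(\gamma)$. For the upper bound we must contract $\gamma$ in $E$ itself. This is impossible in a general spanning set, as Griffiths' double cone shows \cite{Griffiths}, because the contractions may become more and more complicated as the neighbourhood shrinks.

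We prove that near any $x\in\Gamma$ the set $E$ is topologically a cone, except inside some thin horns around $\Gamma$. We do not describe $E$ inside a horn. Instead we compare the finitely many curves which run along it, namely the arcs of $\gamma$ and the edges of the sheets which enter the horn. Two such curves are either equivalent near $x$, or they differ at infinitely many scales. In the second case they spell long words in a free product, with almost no cancellation between them, and so the horn imposes no relation on them. It follows that $\gamma$ is a product of conjugates of small loops, each spanned by a small part of $E$, and iteration gives the disk.

To pass from one horn to the next we need cross-sections of $E$ which contain no loop. These come from a Liouville theorem, based on the fact that any cross-section of a size minimizer can be extruded along the curve to give a competitor.

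\medskip
\textbf{Organization of the paper.} Section \ref{sec:prel} fixes the terminology, states the complete result, and proves an epiperimetric inequality. Section \ref{sec:proof} proves the two bounds, assuming the description of $E$ near $\Gamma$ given in Proposition \ref{prop:structure}. That proposition is proved in Section \ref{sec:structure}.

\section{Preliminaries and main statement}\label{sec:prel}

Balls $B(x,r)$ are closed. A \emph{finite forest} is a set homeomorphic to a finite graph without cycles. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Coverings and null loops}

By a \emph{covering} we always mean a principal bundle with a discrete group, acting on the right. The group is arbitrary. A covering is \emph{trivial} over a subset if it has a continuous section there. Lifting defines the \emph{transport} of fibres along a path. We use the following standard facts freely.
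\begin{itemize}
\item Coverings can be pulled back by continuous maps and pushed forward by group homomorphisms.
\item Coverings of finitely many compact sets, with compatible isomorphisms over the intersections, glue to a covering of the union.
\item Every covering is trivial over a contractible compact set, such as a cone, and over a finite forest.
\end{itemize}

\begin{definition}
A loop in a compact set $K\subset\R^n$ is \emph{null in $K$} if its lifts to every covering of $K$ are closed.
\end{definition}

If $\lambda$ is null in $K$ and $\varphi$ is continuous, then $\varphi\circ\lambda$ is null in $\varphi(K)$.

\begin{lemma}\label{lem:nbhd}
A loop is null in $K$ if and only if it is null-homotopic in every open neighbourhood of $K$.
\end{lemma}

\begin{proof}
For one implication, restrict to $K$ the universal covering of the component of the neighbourhood which contains the loop, extended trivially over the other components. For the converse, any covering of $K$ is pulled back from the nerve of a finite open cover, and the map to the nerve extends to a neighbourhood of $K$.
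\end{proof}

\subsection{Minimal sets}

Let $U\subset\R^n$ be open, and let $N$ be relatively closed in $U$ with locally finite $\HH^2$ measure. We call $N$ \emph{minimal} if no Lipschitz deformation compactly supported in a ball of $U$ decreases its measure, and \emph{reduced} if it is the support of $\HH^2|_N$ in $U$. We denote by $\mathbb Y$ any union of three half-planes meeting at $120^\circ$ along their common edge. We need four known results.
\begin{itemize}
\item[(R1)] A reduced minimal set is rectifiable, stationary, and locally homeomorphic to a cone over a finite graph. A minimal cone made of half-planes with a common edge is a plane or a $\mathbb Y$. See \cite{Almgren,Taylor,David09}.
\item[(R2)] A sequence of reduced minimal sets with locally bounded measures subconverges to a reduced minimal set, both locally in Hausdorff distance and as varifolds of multiplicity one. See \cite[Section 3]{David09} and \cite{Allard}.
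\item[(R3)] Near a point where this limit is a smooth surface, the convergence is smooth \cite{Allard}. Near a point where it coincides with a $\mathbb Y$, the sets eventually consist of three $C^1$ faces meeting along a $C^1$ curve, and they converge in $C^1$. See \cite{Simon93,CES}.
\item[(R4)] Let $\mathcal C$ be a class of relatively closed subsets of $U$, stable under compactly supported Lipschitz deformations in $U$, with $\inf_{\mathcal C}\HH^2<\infty$. For any minimizing sequence $N_k$, a subsequence of $\HH^2|_{N_k}$ converges weakly in $U$ to $\HH^2|_N$, where $N$ is a reduced minimal set. This is the direct method of \cite{Labourie}.
\end{itemize}
On a rectifiable set, $v^\top$ and $v^\perp$ denote the tangential and normal parts of a vector $v$.

\subsection{Main result}

\begin{definition}
A compact set $E\supset\Gamma$ \emph{spans} $\gamma$ if $\gamma$ is null in $E$. A \emph{minimizer} is a spanning set $E$ of least $\HH^2$ measure such that $E\setminus\Gamma$ is reduced.
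\end{definition}

Continuous maps which fix $\Gamma$ preserve spanning. Hence $E\setminus\Gamma$ is minimal in $\R^n\setminus\Gamma$ for every minimizer $E$, and Theorem \ref{thm:intro} is contained in the following statement.

\begin{theorem}\label{thm:main}
Let $\gamma$ satisfy {\rm(H)}. Then minimizers exist, and
\[
\mathcal S(\gamma)=\min\left\{\HH^2(E)\ \middle|\ E\text{ spans }\gamma\right\}.
\]
Every minimizer is the image of a continuous map $f:D\to\R^n$ with $f=\gamma$ on $\Su$.
\end{theorem}

\subsection{An epiperimetric inequality}

The last tool we need will give the uniqueness of tangent cones. Inequalities of this kind originate with Reifenberg \cite{Reifenberg}, and were proved for soap films near particular cones in \cite{Taylor,DavidCurve}. The use of a \L ojasiewicz inequality goes back to Simon \cite{Simon83}, and the logarithmic form follows \cite{ESV}.

Fix a finite set $V\subset\mathbb S^{n-1}$, and let $L$ be the union of the radii ending at $V$. Let $Z\subset\mathbb S^{n-1}$ be a compact set containing $V$. A \emph{filling} of $Z$ is a compact set $F\subset B(0,1)$ containing $Z\cup L$, all of whose coverings are trivial over $Z\cup L$. Let $\A(Z)$ be the infimum of $\HH^2(F)$ over all fillings.

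\begin{prop}\label{prop:epi}
For every $\ell_0\ge0$ there are $c,\delta>0$ and $\beta\in(1,2)$ such that
\[
\A(Z)\le \tfrac12\ell-c(\ell-\ell_0)_+^\beta\qquad\text{whenever }\ell:=\HH^1(Z)\le\ell_0+\delta.
\]
\end{prop}

\begin{proof}
We take $\delta\le1$.

\emph{Step 1: reduction to a finite graph.} By Eilenberg's inequality there is a cubical grid of any mesh $\tau$ whose walls meet $Z$ in a finite set. Let $P$ be the union of this set and $V$. For each closed cube $Q$, split $Z\cap Q$ into finitely many disjoint compact parts, each containing at most one component which meets $P$. Such a component is a continuum of finite length, so it contains a finite tree through its points of $P$. The union of these trees is a finite graph $X\subset Z$.

Cone off each part from one of its points. The cones have total measure at most $C\tau$. Adding them to a filling of $X$ gives a filling of $Z$, because a section over $X\cup L$ extends over each part, and different parts meet only in $P$. Thus $\A(Z)\le\A(X)+C\tau$.

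\emph{Step 2: reduction to boundedly many edges.} Repeatedly remove leaves and isolated vertices not in $V$. Restoring them adds no area to a filling. Then suppress the vertices of degree two not in $V$, keeping one on each circle component. If $N$ edges remain, the first Betti number is at least $N/3-\#V$.

Suppose that $N$ is large, and set aside the $\lceil N/6\rceil$ longest edges. The others have length at most $C/N$ and form a graph with first Betti number at least $N/7$. By the Moore bound \cite{AHL}, applied to a suitable component, they contain a cycle with at most $C\log N$ edges. Let $a$ be the length of the longest edge of this cycle. The cone over the cycle from one of its points has measure at most
\[
C(a\log N)^2\le Ca(\log N)^2/N\le a/4.
\]
Delete that edge. A filling of the remaining graph, together with this cone, fills the original graph. By repeating the procedure we reach a graph $X'$ with boundedly many edges such that
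\begin{equation}\label{eq:reduce}
\A(X)\le\A(X')+\tfrac14\big(\HH^1(X)-\HH^1(X')\big).
\end{equation}

\emph{Step 3: homotopies.} Consider Lipschitz maps $\varphi:X'\to\mathbb S^{n-1}$ fixing $V$. Let $\ell(\varphi)$ be the length with multiplicity, and define $\A(\varphi)$ by asking that coverings pull back trivially to $X'\cup L$. The cone gives $\A(\varphi)\le\ell(\varphi)/2$. Let $\varphi_s$, $0\le s\le1$, be a Lipschitz homotopy of such maps with speed at most $\sigma$. The surface $\rho\,\varphi_{2-2\rho}$, $\frac12\le\rho\le1$, together with a rescaled filling of $\varphi_1$, gives
\begin{equation}\label{eq:shell}
\A(\varphi_0)\le(1+2\sigma^2)\int_{1/2}^1\rho\,\ell(\varphi_{2-2\rho})\,d\rho+\tfrac14\A(\varphi_1).
\end{equation}
We say that the homotopy \emph{gains} $\Delta$ if $\ell(\varphi_s)\le\ell(\varphi_0)-s\Delta/2$ and $\sigma^2\le C\Delta$. Applying \eqref{eq:shell} to a small fixed initial portion of such a homotopy, we get
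\begin{equation}\label{eq:gain}
\A(\varphi_0)\le\tfrac12\ell(\varphi_0)-c\Delta.
\end{equation}

Subdivide $X'$ into boundedly many edges of length at most a small constant $\eta$. There are finitely many combinatorial types, and we fix one. Let $v$ be the list of positions of the vertices not in $V$, and let $\mathcal L(v)$ be the sum over all edges of the spherical distance between the endpoints. Put $\ell'=\HH^1(X')$ and $g=\ell'-\mathcal L(v)$.

First we straighten the edges. Parametrize an edge of length $l$, and the geodesic of length $d$ with the same endpoints, on $[0,1]$ with constant speed. Interpolate linearly between them in normal coordinates, and let $h$ be their difference. For small $\eta$, the Poincar\'e inequality shows that the Dirichlet energy has second derivative at least $\int|h'|^2$ along the interpolation. The energy is least at the geodesic. Hence $\sup|h|^2\le2(l^2-d^2)$, and the length at time $s$ is at most $((1-s)l^2+sd^2)^{1/2}\le l-s(l-d)/2$. This homotopy gains $g$.

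Next we move the vertices, assuming $\mathcal L(v)>\ell_0$. The function $\mathcal L$ is Lipschitz and subanalytic on a product of spheres, and it is uniformly semiconvex where all edges are shorter than $1$. By the nonsmooth \L ojasiewicz inequality \cite[Theorem 3.1]{BDL} and compactness, there are $\delta>0$ and $\beta\in(1,2)$ such that every subgradient of $\mathcal L$ at a point $v'$ has norm at least $c(\mathcal L(v')-\ell_0)^{\beta/2}$, provided $0<\mathcal L(v')-\ell_0\le\delta$.

Let $v'$ minimize $\mathcal L+K\operatorname{dist}(\cdot,v)^2$, with $K$ a large constant. Then
\[
\Delta:=\mathcal L(v)-\mathcal L(v')\ge K\operatorname{dist}(v,v')^2,
\]
and $\mathcal L$ has a subgradient of norm $2K\operatorname{dist}(v,v')$ at $v'$. Either $\Delta\ge(\mathcal L(v)-\ell_0)/2$, or the \L ojasiewicz inequality applies at $v'$. In both cases $\Delta\ge c(\mathcal L(v)-\ell_0)^\beta$. By semiconvexity, moving from $v$ to $v'$ along a geodesic, while keeping the edges geodesic, gains $\Delta$.

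From \eqref{eq:shell} and \eqref{eq:gain} we now have both
\[
\A(X')\le\tfrac12\ell'-cg\qquad\text{and}\qquad \A(X')\le\tfrac12\ell'+Cg-c(\ell'-g-\ell_0)_+^\beta .
\]
A convex combination gives $\A(X')\le\frac12\ell'-c(\ell'-\ell_0)_+^\beta$. By Step 1 and \eqref{eq:reduce},
\[
\A(Z)\le\tfrac12\ell-\tfrac14(\ell-\ell')-c(\ell'-\ell_0)_+^\beta+C\tau\le\tfrac12\ell-c(\ell-\ell_0)_+^\beta+C\tau ,
\]
and we let $\tau\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Lower bound}

\begin{prop}\label{prop:lower}
There is a minimizer $E$, and $\mathcal S(\gamma)\ge\HH^2(E)$.
\end{prop}

\begin{proof}
The image of any disk bounded by $\gamma$ spans $\gamma$, and a cone over $\gamma$ has finite measure. So only existence needs proof. Take a minimizing sequence of spanning sets $E_k$. After a projection they lie in a fixed ball. Apply (R4) to $E_k\setminus\Gamma$ in $U=\R^n\setminus\Gamma$, and let $E=N\cup\Gamma$. This set is compact and $\HH^2(E)\le\lim\HH^2(E_k)$.

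To see that $E$ spans $\gamma$, take a fine cubical grid and let $P$ be the union of the closed cubes which meet $E$. The measure of $E_k$ in the other cubes tends to zero. For large $k$, the Federer--Fleming projection \cite[Proposition 3.1]{DS}, continued by radial projections in the $2$-faces, gives a continuous map which fixes $P$ and sends $E_k$ into the union of $P$ and finitely many edges. By Lemma \ref{lem:nbhd}, $\gamma$ contracts in this finite complex. Attaching edges is injective on fundamental groups, so $\gamma$ contracts in $P$. As the grid is arbitrarily fine, $E$ spans $\gamma$.
\end{proof}

\subsection{Upper bound}

From now on $E$ is any minimizer.

Near a point $x\in\Gamma$, the curve consists of finitely many $C^{1,\alpha}$ subarcs of $\gamma$ issuing from $x$. We call them the \emph{wires} at $x$. They are parametrized arcs, and we distinguish them even when their images meet or coincide. Their number is bounded by a constant $p=p(\gamma)$. Let $V_x$ be the set of their initial directions.

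For a point $y$ near $x$ and for $e\in V_x$, write $t=|y-x|$ and let $z$ be the component of $y-x$ orthogonal to $e$. Put
\[
w(t):=\frac{t}{\log|\log t|},\qquad \Omega_{x,e}:=\{y\ |\ (y-x)\cdot e\ge0,\ |z|\le w(t)\}.
\]
We call $\Omega_{x,e}$ a \emph{horn}; only small values of $t$ are considered. A radius $\rho$ is a \emph{cut} at $x$ if, for every $e\in V_x$, the set
\[
E\cap\{t=\rho,\ (y-x)\cdot e>0,\ |z|\le20w(\rho)\}
\]
is contained in a finite forest.

\begin{prop}\label{prop:structure}
For every $x\in\Gamma$ there is $r_0>0$ such that the following holds in $B(x,r_0)$.
\begin{itemize}
\item[(a)] The horns meet only at $x$. The wires of direction $e$ lie, except for $x$, in $\inte\Omega_{x,e}$. The set $E\cap\partial\Omega_{x,e}$ consists of $x$ and finitely many $C^1$ arcs issuing from $x$ and otherwise disjoint, which we call \emph{strands}. They are parametrized by $t$, and their directions tend to $e$ as $t\to0$.
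\item[(b)] The set $Y_x:=E\cap B(x,r_0)\setminus\bigcup_e\inte\Omega_{x,e}$ is homeomorphic to a cone with vertex $x$ over a finite, possibly empty, graph.
\item[(c)] For every $r\le r_0/2$ there is a cut $\rho$ with $|\rho-r|\le30w(r)$.
\end{itemize}
\end{prop}

A path in $E$ is \emph{free} if it meets $\Gamma$ at most at its endpoints, and lies in $Y_x$ near any such endpoint $x$. A loop is \emph{tame} if it is a finite concatenation of free paths and of subarcs of $\gamma$, run in either direction. The heart of the upper bound is the following subdivision lemma.

\begin{lemma}\label{lem:crucial}
Let $\lambda$ be a tame loop which is null in a compact set $K\subset E$. Let $\delta>0$, and let $O$ be the open $\delta$-neighbourhood of $K$. Then, in $\pi_1(E\cap O)$, the loop $\lambda$ is a product of conjugates of tame loops, each null in a compact subset of $E\cap O$ of diameter at most $\delta$.
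\end{lemma}

Before proving it, we deduce the upper bound.

\begin{prop}\label{prop:upper}
There is a continuous map $f$ of $D$ onto $E$ with $f=\gamma$ on $\Su$. In particular $\mathcal S(\gamma)\le\HH^2(E)$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:crucial} to $\gamma$, with $K=E$ and $\delta=1/2$. It extends $\gamma$ to a continuous map into $E$, defined on $D$ minus finitely many round open holes with disjoint closures. Each hole is bounded by a tame loop which is null in a set of diameter at most $1/2$. Repeat the construction in each hole, with $\delta=2^{-k}$ at the $k$-th stage, and choose the holes of that stage with diameter at most $2^{-k}$.

Consider a hole of stage $k$, and the small set $K$ in which its boundary loop is null. All values assigned later in this hole lie within $\sum_{j>k}2^{-j}$ of $K$. They therefore form a set of diameter at most $3\cdot2^{-k}$. Since $E$ is closed, the map extends to a continuous $f:D\to E$. The set $f(D)$ spans $\gamma$, so it has full measure in $E$. It is closed and $E\setminus\Gamma$ is reduced, so $f(D)=E$.
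\end{proof}

Propositions \ref{prop:lower} and \ref{prop:upper} give Theorem \ref{thm:main}. To prove Lemma \ref{lem:crucial} we first determine which relations a horn can impose.

Fix $x$ and $e$, and let $T=E\cap\Omega_{x,e}\cap B(x,r_0)$. Let $\sigma_1,\dots,\sigma_N$ be the wires and strands of $T$, oriented away from $x$. For $0<a<b\le r_0$, we call $(g_1,\dots,g_N)\in G^N$ a \emph{holonomy on $[a,b]$} if there is a covering of $T$ with group $G$, with sections $s_-$ over $\{t\le a\}$ and $s_+$ over $\{t\ge b\}$, such that transport along $\sigma_i$ takes $s_-$ to $s_+g_i$ for each $i$.

Constant vectors are holonomies, and so are homomorphic images of holonomies. If $(g_i)$ and $(g_i')$ are holonomies on $[a,b]$ and $[a',b']$ with $b\le a'$, then gluing shows that $(g_i'g_i)$ is a holonomy on $[a,b']$.

Write $i\sim j$ if there is $b_0>0$ such that $g_i=g_j$ for every holonomy on a subinterval of $(0,b_0]$. This is an equivalence relation. We fix one number $b_0=b_0(x)$ which works for all equivalent pairs in all the horns at $x$.

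\begin{lemma}\label{lem:holonomy}
Let $H$ be a group, and let $h_1,\dots,h_N\in H$ satisfy $h_i=h_j$ whenever $i\sim j$. For every $b\in(0,b_0]$ there is a group $G\supset H$ in which $(h_i)$ is a holonomy on a subinterval of $(0,b]$.
\end{lemma}

\begin{proof}
Every inequivalent pair is distinguished by holonomies on intervals arbitrarily close to $0$. Multiply one of these for each pair, placing their values in different factors of a direct product. Include one more factor $\mathbb Z$, with the constant vector $1$. This gives, arbitrarily close to $0$, a holonomy $(g_i)$ such that $g_i=g_j$ exactly when $i\sim j$, and no entry is trivial or the inverse of an entry.

Choose $19$ such holonomies $(g_i^{(l)})$ on successive subintervals of $(0,b]$, with groups $G_1,\dots,G_{19}$. Let $G$ be the quotient of $H*G_1*\dots*G_{19}$ by the relators
\[
h_i^{-1}g_i^{(19)}\cdots g_i^{(1)},
\]
one for each equivalence class. The image of $(h_i)$ in $G$ is a holonomy. It remains to see that $H$ embeds in $G$.

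Each letter $(g_i^{(l)})^{\pm1}$ occurs exactly once among the cyclic relators and their inverses. Suppose that two elements of the symmetrized set of relators begin with a common word of syllable length at least $4$. Its second and third letters are whole letters of both cyclic words, and one of them lies in some $G_l$. This letter determines the relator and its position in it, so the two elements are equal. Hence pieces have length at most $3$, whereas relators have length at least $19$. This is the condition $C'(1/6)$ over a free product. Under this condition every factor embeds in the quotient \cite[Chapter V, Corollary 9.4]{LS}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:crucial}]
Call \emph{breakpoints} the endpoints of the paths and subarcs which form $\lambda$. For each $x\in\Gamma$ choose $r_x>0$ so small that:
\begin{itemize}
\item $10r_x\le\min\{\delta,b_0(x)\}$ and $w(10r_x)\le r_x/(10^4p)$;
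\item in $B(x,10r_x)$ the curve consists of the wires at $x$, and all wires and strands have direction within $10^{-3}$ of the axis of their horn;
\item $B(x,10r_x)$ contains no breakpoint other than $x$, and in this ball the free paths of $\lambda$ avoid the interiors of the horns at $x$.
\end{itemize}

\emph{Step 1: dividing a neighbourhood of the curve into pieces.} We choose balls $B_j=B(x_j,\rho_j)$ greedily, as in Besicovitch's covering theorem. Take $x_j\in\Gamma\setminus\bigcup_{i<j}\inte B_i$ with $r_j:=r_{x_j}$ at least $1/1.1$ times the supremum of $r_x$ on this set. The radius $\rho_j\in[r_j,1.1r_j]$ will be a cut at $x_j$. Thus $r_j\le1.1r_i$ for $i<j$. The process stops. Otherwise the separation of the centres would force $r_j\to0$, while by compactness some $x$ would never be covered and would satisfy $r_x\le1.1r_j$ for all $j$.

To choose $\rho_j$, consider a horn at $x_j$ with axis $e$, up to distance $1.2r_j$ from $x_j$. Suppose that it meets an earlier ball $B_i$ at a point other than $x_j$. Then it lies in $B(x_i,10r_i)$, so its wires run along wires of $x_i$, which are almost radial. Hence $e$ is within $1/100$ of the direction from $x_j$ to $x_i$. The horn therefore crosses $\partial B_i$ almost orthogonally, in a set of diameter at most $3w(1.2r_j)$. Afterwards it stays in $\inte B_i$, since its length is at most $1.32\rho_i$.

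The crossings of this horn with two spheres $\partial B_i$ and $\partial B_{i'}$, $i<i'<j$, are at distance at least $r_j/10$. Otherwise, seen from a point of the first crossing, $x_{i'}$ would lie at distance at most $1.35\rho_i$, in a direction within $1/4$ of the inner normal of $B_i$. This would put $x_{i'}$ in $\inte B_i$.

By Proposition \ref{prop:structure}(c), we can choose the cut $\rho_j$ so that $\partial B_j$ avoids the first crossing of each horn at $x_j$. Stop each horn at $\partial B_j$, or at its first crossing if that comes sooner. Discard it if this leaves only $x_j$. We call the intersection $Q$ of $E$ with a stopped horn a \emph{piece}, the point $x_j$ its \emph{apex}, and its part $\Sigma$ on the stopping sphere its \emph{end}.

The end is a finite forest. Indeed, if the stopping sphere is $\partial B_i$, $i\le j$, then $\Sigma$ lies within $10w(\rho_i)$ of the axis of a horn at $x_i$. So $\Sigma$ is contained in a finite forest, from which it is cut out at the finitely many endpoints of the strands.

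Let $Q^\circ$ be $Q$ without its apex, its strands and its end, and put $M=E\setminus\bigcup_QQ^\circ$. A piece $Q$ with apex $x_j$ lies in $B_j$ and avoids the interiors of the earlier balls. The set $Q^\circ$ lies in $\inte B_j$ and avoids the earlier balls. Consequently $Q\cap M=Q\setminus Q^\circ$, different pieces meet only in $M$, and $M\cap\Gamma$ is finite. Every breakpoint on $\Gamma$ is one of the centres. Hence $\lambda$ is a finite concatenation of paths in $M$ and of wires which run between the apex and the end of a piece.

\emph{Step 2: a covering of $M\cap O$.} Let $y\in M\cap\Gamma$. Each wire at $y$ starts in some $Q^\circ$, and $y$ is the apex of $Q$ or lies in its end. In both cases, near $y$, the set $Q^\circ$ contains the part of $E$ in the corresponding open horn at $y$. Thus $M\subset Y_y$ near $y$.

By (R1) and Proposition \ref{prop:structure}(b), $M$ is therefore, near each of its points, a closed subset of a locally contractible subset of $E$. Its relative boundary lies in the finite union of arcs and points $\bigcup_Q(Q\setminus Q^\circ)\subset M$. So small loops of $M$ contract in small subsets of $E$. Also, $M$ is locally path connected: follow a short path until it first meets this union of arcs, and continue within the union.

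Let $\mathcal N$ be the normal subgroup of $\pi_1(E\cap O)$ generated by the small tame null loops in the statement, and let $H=\pi_1(E\cap O)/\mathcal N$. Over $y\in M\cap O$, take as fibre the paths in $E\cap O$ from the base point of $\lambda$ to $y$, modulo homotopy and $\mathcal N$. By the preceding paragraph this defines a covering with group $H$, in which transport is concatenation of paths. Over the components which cannot be joined to the base point, take the trivial covering.

\emph{Step 3: extension over the pieces.} Let $Q$ be a piece which meets $K$, so that $Q\subset O$. Choose a point $o$ in the fibre over its apex, and a section $s$ over its end $\Sigma$. Stop the wires and strands $\sigma_i$ of $Q$ at $\Sigma$. Define $h_i\in H$ by requiring that $o$ followed by $\sigma_i$ be $sh_i$. If the apex cannot be joined to the base point, choose $o$ and $s$ constant on its path component and put $h_i=1$.

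We claim that $h_i=h_j$ when $i\sim j$. Any covering of $Q$, with any section over $\Sigma$, can be continued trivially beyond $\Sigma$. It is also trivial near the apex, so it defines a holonomy on a subinterval of $(0,b_0]$. The $i$-th and $j$-th entries of this holonomy are equal. Applied to trivial coverings with arbitrary locally constant sections, this shows that $\sigma_i$ and $\sigma_j$ end in the same tree of $\Sigma$. Applied to arbitrary coverings, it shows that the loop formed by $\sigma_i$, an arc in this tree, and $\sigma_j^{-1}$ is null in $Q$. This loop is tame, because $\Sigma$ lies on a sphere transversal to the wires. Its conjugates thus belong to $\mathcal N$, which proves the claim.

By Lemma \ref{lem:holonomy}, after enlarging $H$ we can realize $(h_i)$ as a holonomy on an interval which lies before $\Sigma$. Restrict the corresponding covering to $Q$. Identify $s_-$ with $o$, continue this identification along the strands, and identify $s_+$ with $s$ over $\Sigma$. These identifications agree at the endpoints of the strands. They glue the covering of $Q$ to that of $M\cap O$, and transport along each wire of $Q$ is again given by concatenation.

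Doing this for the finitely many pieces which meet $K$, we obtain a covering of $K$ with a group $G\supset H$. Its monodromy along $\lambda$ is the class of $\lambda$ in $H$. Since $\lambda$ is null in $K$, this class is trivial, that is, $\lambda\in\mathcal N$.
\end{proof}

\section{The structure of a minimizer near the curve}\label{sec:structure}

It remains to prove Proposition \ref{prop:structure}. To show that a competitor $E'$ spans $\gamma$, we will always turn a covering of $E'$ into a covering of $E$ with the same monodromy along $\gamma$.

\subsection{Tangent cones}

\begin{lemma}\label{lem:upper}
There is $C$ such that $\HH^2(E\cap B(y,r))\le Cr^2$ for all $y\in\Gamma$ and $r>0$.
\end{lemma}

\begin{proof}
Let $B=B(y,r)$ and $a(r)=\HH^2(E\cap B)$. Replace $E\cap B$ by the cone from $y$ over $(E\cap\partial B)\cup(\Gamma\cap B)$. A covering of the new set is trivial over this cone, and we may replace it there by the trivial covering of $E\cap B$. So the new set spans $\gamma$. Divide $\gamma$ into finitely many almost straight arcs, at distances $d_i$ from $y$. For almost every $r\le1$, minimality gives
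\[
a(r)\le\tfrac r2a'(r)+C\sum_{d_i\le r}(d_ir+r^{2+\alpha}).
\]
Thus $(a/r^2)'\ge-C\sum_{d_i\le r}(d_ir^{-2}+r^{\alpha-1})$, and the integral of the right-hand side over $(0,1)$ is bounded independently of $y$.
\end{proof}

A \emph{blow-up} is a limit of sets $(E-y_k)/\rho_k$ with $y_k\in\Gamma$ and $\rho_k\to0$. By Lemma \ref{lem:upper} and (R2), every such sequence subconverges, locally in Hausdorff distance and as varifolds of multiplicity one. No mass concentrates on the limit of the rescaled curves, and the blow-up is minimal outside that limit. By a diagonal argument, limits of dilates of a blow-up about points of the limit curves are again blow-ups.

\begin{lemma}\label{lem:net}
Suppose that a blow-up is a cone, and the limit curves are finitely many of its rays; or that it is a cylinder, and they are finitely many of its lines. Let $Z$ be its cross-section and $P\subset Z$ the corresponding finite set. Then $Z$ is a locally finite graph with geodesic edges, and its vertices outside $P$ are triple junctions.
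\end{lemma}

\begin{proof}
Outside $P$ the set $Z$ is a stationary $1$-varifold of multiplicity one. It is therefore a locally finite geodesic net \cite{AA}, and (R1) identifies the vertices. At $q\in P$ the monotonicity formula still holds, since the radial vector field vanishes at $q$. So the tangent cones of $Z$ at $q$ are finite unions of rays, and by (R2) they have multiplicity one. By (R3), near $q$ the set $Z$ has no other vertex and crosses small spheres almost orthogonally. Hence it consists of finitely many geodesics ending at $q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:structure}(a),(b)]
Take $x=0$, write $B_r=B(0,r)$, and set
\[
\Theta(r)=\frac{\HH^2(E\cap B_r)}{r^2},\qquad \ell(r)=\frac{\HH^1(E\cap\partial B_r)}{r},\qquad \kappa(r)=\int_{E\cap B_r}\Big(1-\frac{|y^\top|}{|y|}\Big).
\]
The coarea formula gives $d\Theta=r^{-2}d\kappa+(\ell-2\Theta)\,dr/r$.

Join each wire in $B_r$ to its tangent radius by geodesic arcs on the spheres $\partial B_t$, $t\le r$. This produces triangles of measure at most $Cr^{2+\alpha}$. Let $Z_r$ be the union of $E\cap\partial B_r$ and the outer sides of these triangles, rescaled to the unit sphere. Its length is $\ell(r)+O(r^\alpha)$. Replace $E\cap B_r$ by the triangles and a rescaled filling of $Z_r$, with $V=V_0$. A covering of the new set has a section over $r(Z_r\cup L)$, and because of the triangles this section is preserved by transport along each wire. So the new set spans $\gamma$, and
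\begin{equation}\label{eq:compare}
\Theta(r)\le\A(Z_r)+Cr^\alpha .
\end{equation}

The cone gives $\ell-2\Theta\ge-Cr^\alpha$ for almost every $r$, so $\Theta$ has a limit $\Theta_0$ at $0$. For a large constant $K$, the function $\psi(r)=\Theta(r)-\Theta_0+Kr^\alpha$ is increasing, tends to $0$, and satisfies $d\psi\ge r^{-2}d\kappa$. Apply Proposition \ref{prop:epi} with $\ell_0=2\Theta_0$. If $\HH^1(Z_r)>\ell_0+\delta$ and $r$ is small, then $r\psi'\ge\delta/2$. Otherwise \eqref{eq:compare} and the bound $\HH^1(Z_r)-\ell_0\ge2\psi-Cr^\alpha$ give
\[
r\psi'\ge c(2\psi-Cr^\alpha)_+^\beta+r^\alpha .
\]
In both cases $r\psi'\ge c\psi^\beta$. Therefore
\[
\int_{E\cap B_r}\frac{|y^\perp|^2}{|y|^4}\le2\psi(r)\le C|\log r|^{-1-2\nu},\qquad 2\nu:=\frac1{\beta-1}-1>0 .
\]
Use the Cauchy--Schwarz inequality and Lemma \ref{lem:upper} on $B_s\setminus B_{s^2}$, and sum over $s=r,r^2,r^4,\dots$. This yields
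\[
\int_{E\cap B_r}\frac{|y^\perp|}{|y|^3}\le C|\log r|^{-\nu}.
\]

Let $\Psi\in C^1_c(\inte B_2)$ have support at distance at least $Cr^\alpha$ from the rays with directions in $V_0$. For $s\le r$ the field $\Psi(y/s)y$ vanishes near $\Gamma$, and stationarity gives
\[
\frac d{ds}\int_{E/s}\Psi=-s^{-4}\int_E y^\perp\cdot\nabla\Psi(y/s).
\]
We integrate in $s$. It follows that $E/r$ has a unique limit $\mathbf C$ as $r\to0$, which is therefore a cone, and that
\begin{equation}\label{eq:rate}
\Big|\int_{E/r}\Psi-\int_{\mathbf C}\Psi\Big|\le C\|\nabla\Psi\|_\infty|\log r|^{-\nu}.
\end{equation}

The error $|\log r|^{-\nu}$ is smaller than every power of $w(r)/r$. Suppose that $y_k\to0$ and $w(|y_k|)/2\le\rho_k\le|y_k|$. Then \eqref{eq:rate} shows that $(E-y_k)/\rho_k$ and $(\mathbf C-y_k)/\rho_k$ have the same limits. The wires lie within $O(t^{1+\alpha})=o(w(t))$ of their tangent rays. By Lemma \ref{lem:net} and (R3), near $0$ the set $Y_0\setminus\{0\}$ thus consists of $C^1$ faces and triple curves, to which the radial direction is almost tangent. It meets the boundaries of the horns transversally, along curves whose directions tend to the axes. This proves (a). The function $t$ has no critical point on the faces, triple curves and strands. Its level sets in $Y_0$ are therefore finite graphs which form a product family, and this proves (b).
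\end{proof}

\subsection{Blow-ups with parallel wires}

Fix a unit vector $e$, and write points as $te+z$ with $z\cdot e=0$. A blow-up $W$ is \emph{straight} if, on each bounded set, the rescaled curves consist of subarcs of $\gamma$ which converge in $C^1$ to finitely many lines parallel to $e$. We call these the \emph{lines} of $W$.

We say that $W$ has \emph{flat ends} if there are distinct unit vectors $u_1,\dots,u_m$ orthogonal to $e$, with $m\ge0$, such that $W$ is the union of a \emph{core}, on which $|z|$ is bounded, and of the graphs
\[
\{te+su_i+v_i(t,s)\ |\ t\in\R,\ s\ge s_0\},\qquad v_i\cdot e=v_i\cdot u_i=0,\quad |v_i|\le C,\quad|\nabla v_i|\le C/s .
\]
Let $W_s$ be the union of the core and the parts of the graphs with second parameter at most $s$, and let $W_s(t)$ be its slice at height $t$. The \emph{terminals} of this slice are its points on the lines of $W$ and the $m$ points $su_i+v_i(t,s)$.

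\begin{lemma}\label{lem:extrude}
Let $W$ be a straight blow-up with flat ends, let $t_*\in\R$, and let $s$ be large. Let $\Phi$ be a finite forest with rectifiable edges in the hyperplane orthogonal to $e$. Suppose that $\Phi$ contains the terminals of $W_s(t_*)$, and joins any two which lie in the same component of $W_s(t_*)$. Then
\begin{equation}\label{eq:extrude}
\limsup_{R\to\infty}\frac{\HH^2(W_s\cap\{|t|\le R\})}{2R}\le\HH^1(\Phi)+\frac Cs ,
\end{equation}
where $C$ depends only on $W$.
\end{lemma}

\begin{proof}
Let $E_k$ be the rescalings which converge to $W$. Put $P=\{z\ |\ |z|\le3s,\ z\cdot u_i\le2s\text{ for all }i\}$, so that $W\cap(\R\times P)=W_{2s}$. Fix $R>|t_*|$. By Lemma \ref{lem:upper} and the coarea formula, for large $k$ there are $a_k\in[-R-1,-R]$ and $b_k\in[R,R+1]$ at which the slices of $E_k\cap(\R\times P)$ have length bounded independently of $k$ and $R$. Let $\Pi=[a_k,b_k]\times P$.

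By (R3), $E_k$ meets the lateral boundary of $\Pi$ in $m$ curves. We call these curves, and the subarcs of the rescaled $\gamma$ which cross $\Pi$, the \emph{rails}. Each rail is a graph over $[a_k,b_k]$ and corresponds to a terminal of $W_s(t_*)$. Limits of continua are connected. Hence, for large $k$, rails through the same component of $E_k\cap\Pi\cap\{t=t_*\}$ have their terminals in the same tree of $\Phi$.

Remove $E_k\cap\inte\Pi$ and insert the following three sets:
\begin{itemize}
\item the product $[a_k,b_k]\times\Phi$;
\item for each rail, the ruled strip which joins it, at equal heights, to the line over its terminal;
\item at each of the heights $a_k$ and $b_k$, a cone over the slices of $E_k\cap\Pi$ and of the preceding two sets.
\end{itemize}
The strips of the subarcs of $\gamma$ have measure $o(1)$. The other $m$ strips are graphs of slope $O(1/s)$ and width $s$. So the inserted measure is at most
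\[
(2R+2)\big(\HH^1(\Phi)+ms+C/s\big)+C(s,\Phi)+o(1).
\]

A covering of the new set has sections $s_-$ and $s_+$ over the two cones. Transport along a rail takes $s_-$ to $s_+h$, where $h$ depends only on the tree of $\Phi$ containing its terminal. These values extend to a locally constant function $h$ on $E_k\cap\Pi\cap\{t=t_*\}$, because different components of a compact set are separated by clopen subsets. Take trivial coverings on the two halves of $E_k\cap\Pi$, and glue them along this slice by $h$. The result agrees with the given covering over $E_k\cap\partial\Pi$ and has the same transport along every rail. So the new set spans the rescaled curve.

Use minimality and let $k\to\infty$, then $R\to\infty$. Since $W_{2s}\setminus W_s$ has measure at least $ms$ per unit height, we obtain \eqref{eq:extrude}.
\end{proof}

The last part of the next lemma is the Liouville theorem mentioned in the introduction. Its proof combines a first variation identity of the type used in \cite{Simon93} with the classical calibration of Steiner trees.

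\begin{lemma}\label{lem:liouville}
Let $W$ be a straight blow-up with flat ends.
\begin{itemize}
\item[(i)] The angles between the $u_i$ are at least $120^\circ$.
\item[(ii)] For every $s$, we have $R^{-1}\int_{W_s\cap\{|t|\le R\}}|e^\perp|^2\to0$ as $R\to\infty$.
\item[(iii)] If $W=\R\times Z$, then the graph $Z$ has no cycle.
\item[(iv)] If the only line of $W$ is the axis $\R e$, then $W=\R\times Z$ for some $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
The left-hand side of \eqref{eq:extrude} is at least $ms-C$. Take any tree through $0,u_1,\dots,u_m$, dilate it by $s$, and join it to all the terminals at bounded cost. Letting $s\to\infty$ shows that the tree has length at least $m$. An angle below $120^\circ$ would allow us to shorten the union of the segments $[0,u_i]$. This proves (i). In particular $m\le3$ and
\begin{equation}\label{eq:subsets}
\Big|\sum_{i\in I}u_i\Big|\le1\qquad\text{for every }I\subset\{1,\dots,m\}.
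\end{equation}

Every slice of finite length contains an admissible forest $\Phi$. By the coarea formula, the integral of $\HH^1(W_s(t))$ in $t$ is the integral of $|e^\top|$ over $W_s$. Choosing a slice of almost least length in \eqref{eq:extrude}, we get
\[
\limsup_{R\to\infty}\frac1{2R}\int_{W_s\cap\{|t|\le R\}}(1-|e^\top|)\le\frac Cs .
\]
The left-hand side increases with $s$, so it vanishes. This proves (ii). If $Z$ in (iii) had a cycle, $\Phi$ could omit a fixed arc of it, and \eqref{eq:extrude} would fail for large $s$.

We turn to (iv). We first claim that, for all $t$ and all large $s$,
\begin{equation}\label{eq:calib}
\HH^1(W_s(t))\ge ms .
\end{equation}
Let $J$ index the terminals $q_i=su_i+v_i(t,s)$ in one component of the slice. The set $J$ does not depend on $s$. If this component misses the axis, then $\sum_Ju_i=0$. Otherwise we could shorten the union of the segments $[0,su_i]$, $i\in J$, by an amount proportional to $s$, by moving their common endpoint, and this would contradict \eqref{eq:extrude}. Now take a tree in the component through its terminals, with a root $o$ which is $0$ if the component meets the axis. Each edge separates a set of terminals from $o$. By \eqref{eq:subsets}, the length of the tree is at least $\sum_Ju_i\cdot(q_i-o)=s\,\#J$. Summing over the components gives \eqref{eq:calib}.

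Let $\chi$ be a smooth even cutoff, equal to $1$ on $[-1,1]$, supported in $[-2,2]$ and nonincreasing on $[0,\infty)$. For large $R$, put $\varphi=\chi(t/R)^2\chi(s/R)$ on $W$, where the last factor is $1$ on the core. The field $\varphi z$ vanishes on the axis, so a cutoff argument shows that its first variation is zero. This reads
\[
\int_W\varphi\,(2-|e^\top|^2)=\int_W\partial_t\varphi\;e^\perp\cdot z^\perp-\int_W\partial_s\varphi\,(s-u^\perp\cdot z^\perp),
\]
where $u=u_i$ on the $i$-th graph. On the other hand, the coarea formula and \eqref{eq:calib} give
\[
\int_W\varphi\,|e^\top|\ge-m\iint s\,\partial_s\varphi\,ds\,dt .
\]
We subtract. On the graphs, $|u^\perp|\le C|\nabla v_i|$ and the area element is $1+O(|\nabla v_i|^2)$. In particular $z^\perp$ is bounded on all of $W$. Using also $|\partial_t\varphi|\le C\sqrt\varphi/R$ and Lemma \ref{lem:upper}, we find
\begin{equation}\label{eq:cacc}
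\int_W\varphi|e^\perp|^2\le C\Big(\int_{W\cap\{|t|\ge R\}}\varphi|e^\perp|^2\Big)^{1/2}+C\sum_i\int_{-2R}^{2R}\int_R^{2R}\Big(|\nabla v_i|^2+\frac{|\nabla v_i|}R\Big)ds\,dt .
\end{equation}
The last term is bounded, so $\int_W|e^\perp|^2<\infty$. Hence the first term on the right tends to $0$, and $\partial_tv_i\in L^2$. By the minimal surface system, the functions $v_i(R\,\cdot)$ subconverge in $C^1_{\rm loc}(\{s>0\})$ to bounded harmonic functions. These limits do not depend on $t$, so they are constant. Thus the last term of \eqref{eq:cacc} also tends to $0$, and $e^\perp=0$ almost everywhere. Testing stationarity with fields parallel to $e$, supported off the axis, shows that $W$ is invariant under translation along $e$.
\end{proof}

An \emph{$m$-book} is the union of a line parallel to $e$, called its spine, and of $m\ge0$ half-planes bounded by it, with mutual angles at least $120^\circ$. Two sets are \emph{$\varepsilon$-close} in $B(y,\rho)$ if every point of either set in the interior of the ball is within $\varepsilon\rho$ of the other set.

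Books with a given spine form a compact family. By (R2), (R3) and Lemma \ref{lem:upper}, we can fix $\varepsilon>0$ with the following property, valid both for $E$ and for its blow-ups.
\begin{itemize}
\item[(F)] Suppose that in $B(y,\rho)$, with $y$ on the curve, the set is $\varepsilon$-close to an $m$-book with spine through $y$, and the curve lies within $2\varepsilon\rho$ of the spine. Then, in the region $|t-t(y)|\le\rho/4$, $\rho/4\le|z-z(y)|\le\rho/2$, the set consists of $m$ smooth graphs over the half-planes, with slope at most $1/100$ and height at most $\rho/1000$.
\end{itemize}

\begin{lemma}\label{lem:flat}
Let $W$ be a straight blow-up whose lines include $\R e$ and lie within distance $\varepsilon$ of it. Suppose that, for all $y\in\R e$ and $\rho\ge1$, $W$ is $\varepsilon$-close in $B(y,\rho)$ to an $m$-book with spine $\R e$. Then $W$ has $m$ flat ends.
\end{lemma}

\begin{proof}
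By (F), $W\cap\{|z|\ge1/2\}$ consists of $m$ minimal surfaces. The map $(t,|z|)$ sends each of them onto a half-plane, and is $K$-quasiconformal with $K<2$. Parametrize such a surface conformally by the upper half-plane, with coordinate $\omega$, so that the points at infinity correspond. The H\"older estimate for quasiconformal maps gives $|z|\le C(1+|\omega|)^K$.

The function $z$ is harmonic, and it is bounded on the real axis. Subtract the Poisson integral of its boundary values and reflect. The growth bound then gives $z=a\operatorname{Im}\omega+O(1)$ for some vector $a$, and $a\neq0$ because $z$ is unbounded. So the surface lies at bounded distance from the half-plane with direction $a/|a|$. These directions are distinct, and far from the axis the surfaces are graphs of small slope over the half-planes, by (F). Interior estimates give $|\nabla v_i|\le C/s$.
\end{proof}

\subsection{Cross-sections without loops}

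\begin{proof}[Proof of Proposition \ref{prop:structure}(c)]
Let $r_k\to0$. It suffices to find a cut within $30w(r_k)$ of $r_k$ for infinitely many $k$, and we pass to subsequences freely. Near the ray of direction $e\in V_x$ we use the coordinates $(t,z)$, where $t=|y-x|$. In the regions considered, their differentials tend uniformly to an isometry, so they do not affect blow-ups. The wires are graphs over $t$ with slopes tending to $0$.

By a \emph{configuration} we mean sequences $t_k$ and $\rho_k$, together with finitely many disjoint families of wires, called \emph{clusters}, with the following property. Each cluster $c$ has a chosen wire $y_c(t)$. After rescaling by $\rho_k$ about $y_c(t_k)$, in the ball of radius $4$ the set $E$ converges to an $m_c$-book, the wires of $c$ converge to its spine, and no other wire is present. We prove the following claim.

\smallskip
\emph{For every configuration and for infinitely many $k$, there is $t$ with $|t-t_k|\le\rho_k$ such that, for every $c$, the slice of $E$ at height $t$ within distance $\rho_k$ of $y_c(t)$ is a finite forest.}
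\smallskip

The claim implies (c). Take $t_k=r_k$, $\rho_k=30w(r_k)$, and one cluster for each $e\in V_x$. By \eqref{eq:rate} and Lemma \ref{lem:net}, the limits are straight blow-ups made of half-planes with a common edge. By Lemma \ref{lem:liouville}(i) they are books.

To prove the claim, we reduce it to the claim for another configuration, which has either more clusters, or the same number of clusters and a smaller value of $\sum_cm_c$. There are at most $p$ clusters, so the reduction terminates.

\emph{Step 1: choice of a scale.} For $|t-t_k|\le\rho_k$, let $\varrho_c(t)$ be the larger of the following two numbers:
\begin{itemize}
\item $\varepsilon^{-1}$ times the largest distance between the wires of $c$ at height $t$;
\item the supremum of the radii $\rho\le2\rho_k$ such that $E$ is not $\varepsilon$-close in $B(y_c(t),\rho)$ to any $m_c$-book with spine through $y_c(t)$, or $0$ if there is no such radius.
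\end{itemize}
Put $\varrho=\max_c\varrho_c$. Then $\sup\varrho=o(\rho_k)$. By (F), at distances from $y_c(t)$ in $(\varrho(t)/4,\rho_k]$, the slice at height $t$ consists of $m_c$ disjoint arcs, each parametrized by this distance. If $\varrho(t_k)=0$, the slices at $t_k$ are stars and we are done.

Otherwise choose $K_k\to\infty$ with $K_k\sup\varrho=o(\rho_k)$. Starting from $t=t_k$, move by at most $K_k\varrho(t)$ to a point where $\varrho$ is more than twice as large, for as long as this is possible. The process stops at a point $t_k'=t_k+o(\rho_k)$ such that
\[
\varrho(t_k')>0,\qquad \varrho(t)\le2\varrho(t_k')\quad\text{for }|t-t_k'|\le K_k\varrho(t_k').
\]

\emph{Step 2: the limits.} Rescale by $\rho_k'=3\varrho(t_k')$ about each $y_c(t_k')$. The limits $W_c$ satisfy the hypotheses of Lemma \ref{lem:flat}, so they have flat ends. For a cluster $c_0$ which realizes $\varrho(t_k')$, either $W_{c_0}$ has at least two lines, or it is not an $m_{c_0}$-book with spine $\R e$.

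By Lemma \ref{lem:liouville}(ii) there are numbers $\tau_j$ with
\[
\sum_c\int_{W_c\cap B(\tau_je,j)}|e^\perp|^2\le1/j .
\]
The translates $W_c-\tau_je$ therefore subconverge to cylinders $\R\times Z_c$. Replace $t_k'$ by $t_k'+\tau_{j(k)}\rho_k'$, where $j(k)\to\infty$ slowly enough and in particular $\tau_{j(k)}=o(K_k)$. Then the rescalings converge to these cylinders, which still satisfy the hypotheses of Lemma \ref{lem:flat}. The lines have not changed. If $W_c$ has only one line, then $W_c$ itself has not changed, by Lemma \ref{lem:liouville}(iv). So the alternative for $c_0$ persists. By Lemmas \ref{lem:net} and \ref{lem:liouville}(iii), each $Z_c$ is a graph without cycles, with finitely many edges, $m_c$ of which are unbounded.

\emph{Step 3: the new configuration.} Choose $\eta>0$ so small that the disks of radius $4\eta$ around the points of $Z_c$ on the lines are disjoint, and $Z_c$ is a star in each of them. By Lemma \ref{lem:liouville}(i), these stars are cross-sections of books. Divide each cluster according to the lines to which its wires converge. With $t_k'$ and $\eta\rho_k'$, this gives a new configuration.

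If some $W_c$ has several lines, the number of clusters has increased. Otherwise, by the monotonicity formula, $\HH^1(Z_c\cap B(0,r))/r$ is nondecreasing in $r$. It goes from the degree of $Z_c$ at $0$ to $m_c$, and it is constant only if $W_c$ is a book with spine $\R e$. So no $m_c$ increases, and $m_{c_0}$ decreases.

Let $t$ be given by the claim for the new configuration, and consider the slice at height $t$ around an old cluster $c$. At distances between $\rho_k'$ and $\rho_k$ it consists of disjoint arcs, by Step 1. Within distance $\rho_k'$, and outside the new disks of radius $\eta\rho_k'$, it is homeomorphic to the corresponding part of $Z_c$, by (R3). Inside the new disks it is a finite forest. The whole slice is thus obtained from a finite forest by replacing some of its vertices with finite forests. It is therefore a finite forest. This proves the claim, and completes the proof of Theorem \ref{thm:main}.
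\end{proof}

\end{document}
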